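\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,hyperref}
\usepackage[textwidth=400pt,textheight=650pt,centering]{geometry}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathbb M}
\newcommand{\V}{\mathbb V}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\w}{\omega}
\newcommand{\wL}{\omega_{\mathrm L}}
\newcommand{\mA}{\mathcal A}
\newcommand{\mB}{\mathcal B}
\newcommand{\mD}{\mathcal D}
\newcommand{\mE}{\mathcal E}
\newcommand{\mF}{\mathcal F}
\newcommand{\mI}{\mathcal I}
\newcommand{\mL}{\mathcal L}
\newcommand{\mP}{\mathcal P}
\newcommand{\mR}{\mathcal R}
\newcommand{\mS}{\mathcal S}
\newcommand{\mZ}{\mathcal Z}
\newcommand{\LL}{\mathfrak L}
\newcommand{\hb}{\mathfrak h^b}
\newcommand{\pp}{\mathfrak p}
\newcommand{\sH}{\mathsf H}
\newcommand{\sA}{\mathsf A}
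\newcommand{\dG}{\mathrm d\Gamma}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Fractional Colors in the\\ Interacting Hofstadter Butterfly}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Hofstadter model of spinless fermions with nearest-neighbor repulsion has fractional quantum Hall phases. For every sufficiently small flux $b$, rational or irrational, and for couplings $\lambda$ between two powers of $b$, there are two intervals of chemical potentials on which the infinite system has exactly one translation-invariant ground state. This state has a gap of order $\lambda b^2$, filling $\nu=1/3$ or $\nu=2/3$, and Hall conductivity $2\pi|\sigma^{\mathrm H}|=\nu$. Neither a gap nor uniqueness is assumed. The starting point is the recently proved gap inequality for Haldane's pseudopotential. From it we derive, by means of area-preserving shears, a Peierls-type inequality for the Laughlin state on the plane. This inequality makes the state stable enough to be carried over to the lattice.
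\end{abstract}

\section{Introduction}

Every color in the Hofstadter butterfly \cite{Hof,OA} is an integer. It labels a gap of the magnetic Laplacian $\hb$ on $\Z^2$ and equals $2\pi$ times the Hall conductivity of the Fermi sea below that gap. Marcelli, Miyao, Monaco, Teufel and Wesle \cite{MMMTW} recently turned this picture into a many-body phase diagram. They showed that each gap extends to a gapped region in the space of fluxes $b$, chemical potentials $\mu$ and couplings $\lambda$, and that it keeps its integer label there. A continuation from $\lambda=0$ cannot tell whether the interaction also creates phases of its own. Since the discovery of the fractional quantum Hall effect \cite{TSG,Lau} it has been expected that it does, and that their labels are fractions \cite{KR}.

We prove this for the simplest interacting model,
\begin{equation}\label{eq:model}
H_{(b,\mu,\lambda)}=\dG(\hb-\mu)+\lambda\sum_{\{y,z\}:\,|y-z|=1}n_yn_z ,
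\end{equation}
with a uniform field, nearest-neighbor hopping and no external potential. Near the corner of the butterfly at small flux and low density we find two open regions, which accumulate at $\lambda=0$. In each of them
\begin{itemize}
\item[(i)] there is exactly one translation-invariant ground state, and it is gapped;
\item[(ii)] the lowest band has filling $\nu$ and $2\pi\sigma^{\mathrm H}=-\nu$, where $\nu=1/3$ in one region and $\nu=2/3$ in the other.
\end{itemize}
The sign is a convention; the lowest integer gap has label $-1$. By \cite{WMMMT}, the fraction in (ii) is the constant in the macroscopic Ohm's law of these states.

The main obstacle is the absence of a solvable point to expand around. At $\lambda=0$ a partially filled band has no gap, so the gap must be produced by the interaction. It is far smaller than both the cyclotron energy and the norm of the interaction terms. Moreover, the natural reference Hamiltonian, Haldane's pseudopotential $H$ \cite{Hal,TK}, lives in the continuum, and its kernel contains all quasihole states besides the Laughlin state. The local topological order and local gap conditions of the general stability theory \cite{MZ} are therefore not at hand.

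Let us recall what is known. The Hall conductance of a gapped state is rational under finiteness assumptions on its anyons \cite{BCFO,Dro}, but such theorems supply no example. As recently as October 2026, Bachmann, Du and Fraas \cite{BDF} recorded that no microscopic model with provably fractional Hall conductance was known. On thin cylinders, gaps were proved for truncated pseudopotentials \cite{NWY}, and the fractional charge transport of the Laughlin wave function was computed \cite{BSSW}. Lattice Hamiltonians have been designed to be solvable with fractionalized excitations \cite{LBKS}, or to have exact Laughlin-type ground states \cite{HLHF,ZCAY}. The model \eqref{eq:model} has no such structure.

The advance on which we build is the inequality $H^2\ge\gamma H$ on the whole Fock space of a large sphere. It was proved by OpenAI \cite{Gap} and, with a smaller constant, by Scheer and Khalaf \cite{SK}. It is the only recent deep result that we use. The closest earlier work is the companion paper \cite{Stab}, which shows that the Laughlin gap on the sphere survives weak one-body potentials. Its proof has three parts: a bound on local observables in zero modes that is linear in the number of missing particles, a particle-loss evolution that removes the interaction energy, and a spectral flow argument based on the resulting relative bound. We follow this plan, and the credit for it belongs to \cite{Stab}. There the first part rests on flux pinning and rotation averages, and the second on a strengthening of the certificate of \cite{Gap}. We need statements about all states of the infinite plane, and we prove both parts differently, from the bare inequality.

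The new tool is a shear flow. Area-preserving linear maps act on the lowest Landau level \cite{ASZ,Hal09}, and after a quasi-local correction they preserve zero modes. Running this flow stretches a density wave to arbitrarily long wavelengths at almost constant amplitude. At long wavelengths incompressibility, in the spirit of \cite{LRY}, bounds the amplitude by the density of quasiholes. The same flow compresses very wide stripes of two zero-mode states to a fixed width, without adding quasiholes. Together these facts show that a zero-mode state with few quasiholes is close to the Laughlin state. We then identify the lowest Hofstadter band with the Landau level, where the repulsion in \eqref{eq:model} becomes $H$ to leading order (compare \cite{TK,SY} in the continuum), and we eliminate the other bands.

We close with two limitations.
\begin{itemize}
\item The coupling lies in a window $b^{s_1}<\lambda<b^{s_0}$, where $s_0$ is an absolute constant and $s_1$ is arbitrary. The repulsion is thus weak compared with the cyclotron gap and strong compared with the band width. We do not treat fixed $\lambda$ as $b\to0$, and we do not compute $s_0$ or the admissible range of $b$.
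\item We obtain only the fractions $1/3$ and $2/3$, because the pseudopotential inequality that we use is the one for filling $1/3$.
\end{itemize}

\paragraph{Structure of the paper.}
Section~\ref{sec:results} introduces the models and states the results. Section~\ref{sec:LLL} proves Theorem~\ref{thm:LLL} on the Laughlin state in the plane. Section~\ref{sec:lattice} deduces Theorem~\ref{thm:gap} on the lattice ground states, and Section~\ref{sec:hall} proves Theorem~\ref{thm:hall} on their Hall conductivity. Appendix~\ref{app:basic} collects the locality notions, and Appendix~\ref{app:tools} contains two technical lemmas.

\section{Model and results}\label{sec:results}

Decay norms $\|\cdot\|_p$, the algebra $\mA_\infty$, interactions, the filters $\mF,\mS$ and the spatial mean $\M$ are defined in Appendix~\ref{app:basic}. We write $\jb x=1+|x|$.

\subsection{The interacting Hofstadter Hamiltonian}

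On $\ell^2(\Z^2)$ let
\[
(\hb f)(y)=-\e^{\ii by_2}f(y-e_1)-\e^{-\ii by_2}f(y+e_1)-f(y-e_2)-f(y+e_2),
\]
and put $E(b)=\min\sigma(\hb)$. The interaction in \eqref{eq:model} is $V=\sum_yV_y$ with $V_y=n_y(n_{y+e_1}+n_{y+e_2})$. The Hamiltonian is invariant under the magnetic translations $T^b_z(a_y)=\e^{-\ii by_1z_2}a_{y+z}$. It belongs to the class of \cite{MMMTW}; the sign of the hopping is changed by $a_y\mapsto(-1)^{y_1+y_2}a_y$.

A state $\w$ is a \emph{ground state} of an interaction $G$ if $\w(A^*[G,A])\ge0$ for all $A\in\mA_\infty$. It is a \emph{locally unique gapped ground state} with gap $g>0$ if
\[
\w(A^*[G,A])\ge g\big(\w(A^*A)-|\w(A)|^2\big),\qquad A\in\mA_\infty .
\]
Equivalently, the GNS Hamiltonian $\hat G$ annihilates the cyclic vector $\Omega$ and is at least $g$ on $\Omega^\perp$. Such states are pure. Following \cite{MMMTW}, a \emph{uniformly gapped region} is an open connected set of parameters that carries a weak$^*$-continuous family of such states with a common gap. The Hall conductivity is
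\begin{equation}\label{eq:sigma}
\sigma^{\mathrm H}=\overline\w\big(\ii[X_2^{\mathrm{OD}},X_1^{\mathrm{OD}}]\big).
\end{equation}
Here $\overline\w$ is the expectation per site and $X_j=\sum_yy_jn_y$. The off-diagonal part $X_j^{\mathrm{OD}}$ is the periodic interaction constructed in \cite{WMMMT}. We only use its basic property $\w([X_j-X_j^{\mathrm{OD}},A])=0$ for $A\in\mA_\infty$.

\subsection{The pseudopotential Hamiltonian}

The lowest Landau level is the space $\LL\cong L^2(\R)$ on which the guiding centers $R_1,R_2$, with $[R_1,R_2]=\ii$, act irreducibly. The orbitals $\phi_m$, $m\ge0$, are the eigenvectors of $L=\frac12(R_1^2+R_2^2-1)$. The magnetic translations $U_x=\e^{\ii(x_2R_1-x_1R_2)}$ induce automorphisms $T_x$ of the CAR algebra over $\LL$. With $a_m=a(\phi_m)$, put
\[
\varrho_x=T_x(a_0^*a_0),\quad h_x=T_x(a_0^*a_0\,a_1^*a_1),\quad
N=\int\varrho_x\frac{\dd x}{2\pi},\quad H=\int h_x\frac{\dd x}{\pi}.
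\]
Then $H$ assigns energy one to each pair of relative angular momentum one. Expanding the center of mass of the pair in orbitals gives, for $u\ge0$,
\begin{equation}\label{eq:gauss}
\int \e^{-u|x|^2}h_x\frac{\dd x}\pi=\sum_{j\ge1}(1+u)^{-j}B_j^*B_j,\qquad
B_j=\frac1{\sqrt2}\sum_{m+n=j}c_{mn}a_na_m,
\end{equation}
where $c_{mn}=(m-n)\,j^{-1/2}\binom jm^{1/2}2^{-j/2}$. Let $P$ be the projection onto $\ker H$ in Fock space. Its range consists of the \emph{zero modes}, whose holomorphic wave functions are divisible by $\prod_{i<j}(z_i-z_j)^3$.

On the sphere with $Q$ flux quanta the orbitals are $\phi_0,\dots,\phi_Q$, and the pseudopotential is $H_Q=\sum_j(B_j^Q)^*B_j^Q$. Here $B_j^Q$ has coefficients $c^Q_{mn}$ proportional to $(m-n)\binom Qm^{1/2}\binom Qn^{1/2}$, normalized by $\sum_{m+n=j}|c_{mn}^Q|^2=1$.

\begin{theorem}[{\cite[Theorem 1.1]{Gap}}]\label{thm:input}
Let $\gamma=1/25$. For all sufficiently large $Q$, one has $H_Q^2\ge\gamma H_Q$ on the whole fermionic Fock space.
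\end{theorem}

Any $\gamma>0$ would do for us. The sectors of fixed particle number and angular momentum are finite-dimensional, and $c^Q_{mn}\to c_{mn}$. Hence on the plane
\begin{equation}\label{eq:fockgap}
H\ge\gamma(1-P).
\end{equation}

\subsection{Main results}

\begin{theorem}\label{thm:gap}
There are constants $s_0<\infty$ and $\bar\mu_0\in(0,\gamma]$ with the following property. Let $s_1>s_0$ and $0<\bar\mu_1<\bar\mu_0$, and put $I_{1/3}=(\bar\mu_1,\bar\mu_0)$ and $I_{2/3}=4-I_{1/3}$. There is $b_0>0$ such that, for $\nu\in\{\frac13,\frac23\}$ and $(b,\mu,\lambda)$ in
\[
\mP_\nu=\Big\{(b,\mu,\lambda):\ 0<b<b_0,\quad b^{s_1}<\lambda<b^{s_0},\quad \mu-E(b)\in\frac{\lambda b^2}{4\pi}I_\nu\Big\},
\]
the following statements hold.
\begin{itemize}
\item[(i)] $H_{(b,\mu,\lambda)}$ has exactly one $T^b$-invariant ground state $\w_{(b,\mu,\lambda)}$. It is a locally unique gapped ground state with gap $\bar\mu_1\lambda b^2/(16\pi)$.
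\item[(ii)] This state is weak$^*$-continuous on $\mP_\nu$. Thus every nonempty open connected set with compact closure in $\mP_\nu$ is a uniformly gapped region.
\item[(iii)] For some $p$, the Hamiltonian $H_{(b,\mu,\lambda)}+V'$ has a locally unique gapped ground state whenever $V'$ is an interaction, periodic or not, with $\|V'\|_p$ sufficiently small.
\end{itemize}
\end{theorem}

\begin{theorem}\label{thm:hall}
On $\mP_\nu$ the density and the Hall conductivity are
\[
\w_{(b,\mu,\lambda)}(n_0)=\nu\,\frac b{2\pi},\qquad 2\pi\sigma^{\mathrm H}=-\nu .
\]
\end{theorem}

Both theorems rest on the following quantum version of the Peierls condition. It says that a state cannot differ from the ground state without paying a proportional amount of energy.

\begin{definition}\label{def:rigid}
Let the interaction $G$ and the gauge-invariant state $\w$ be invariant under a lattice of translations. The pair $(G,\w)$ is \emph{rigid} with constants $(g,\kappa,p)$ if $\w$ is a locally unique gapped ground state of $G$ with gap $g$, and
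\begin{equation}\label{eq:peierls}
\M_x\,\w'(W_x)\le\kappa\,\M_x\,(\w'-\w)(G_x)
\end{equation}
for every gauge-invariant state $\w'$ and every interaction $W$ with $\|W\|_p\le1$ and $W_x\Omega=0$ for all $x$.
\end{definition}

\begin{theorem}\label{thm:LLL}
On the CAR algebra over $\LL$ there is exactly one gauge- and translation-invariant state $\wL$ with $\wL(h_0)=0$ and $\wL(\varrho_0)=1/3$. There are $\bar\mu_0\in(0,\gamma]$, $C$ and $p$ such that, for $0<\bar\mu\le\bar\mu_0$, the pair $(H-\bar\mu N,\wL)$ is rigid with constants $(\bar\mu,C/\bar\mu,p)$.
\end{theorem}

By Proposition~\ref{prop:stab}, the gap of $\wL$ therefore survives every weak short-range perturbation that conserves the particle number.

\section{Proof of Theorem \ref{thm:LLL}}\label{sec:LLL}

In this section states are gauge invariant. Observables are gauge-invariant elements of $\mA_\infty$ unless they are given explicitly in terms of the $a_m$. We write $\w_x=\w\circ T_x$ and $\delta=\ii[H,\cdot\,]$. The filters $\mF,\mS$ are those of $H$ with bandwidth $\beta/4$, where $\beta=3\gamma/(4\e)$. Put
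\[
\mI=\{A:AP=0\},\qquad \mD=\mI\cap\mI^*,\qquad \mB=\{A:[A,P]=0\}.
\]
By \eqref{eq:fockgap}, $\mF$ takes values in $\mB$. The maps $\mF,\mS,\delta$ preserve $\mD$, which is an ideal in $\mB$. Let $\mZ$ be the set of \emph{zero-mode states}, those with $\w(h_x)=0$ for all $x$. They are stationary, so $\w\circ\mF=\w$ for $\w\in\mZ$.

The proof has three parts.
\begin{enumerate}
\item Every state can be turned into a zero-mode state at a cost proportional to its energy (Sections~\ref{sec:ideal} and~\ref{sec:cool}).
\item A zero-mode state differs from $\wL$ by at most a multiple of its quasihole density (Sections~\ref{sec:shear} and~\ref{sec:few}).
\item These two facts give rigidity (Section~\ref{sec:concl}).
\end{enumerate}

\subsection{Observables that vanish on zero modes}\label{sec:ideal}

Put $\sH=\int\jb x^{-11}h_x\,\dd x$ and $H^{(s)}=\sum_j\e^{-j/s}B_j^*B_j$. By \eqref{eq:gauss}, $H^{(s)}\le Cs^{11/2}\sH$ for $s\ge1$. Let $\Pi_M$ project onto $\bigcap_{j\le M}\ker B_j$, with $\Pi_0=1$. This projection involves only the orbitals $m\le M$.

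\begin{lemma}\label{lem:ideal}
There is $p$ such that the following hold.
\begin{itemize}
\item[(a)] $1-\Pi_M\le\e\gamma^{-1}H^{(M^2)}\le CM^{11}\sH$ for $M\ge1$.
\item[(b)] $A^*A\le C\|A\|_p^2\,\sH$ for $A\in\mI$, and $\pm A\le C\|A\|_p\,\sH$ for $A=A^*\in\mD$.
\item[(c)] For fixed $A\in\mD$ and $M\to\infty$, one has $A^*\Pi_MA\le o(1)\sH$ and, uniformly in $\psi$, $|\langle\psi,\Pi_MA\psi\rangle|\le o(1)\langle\psi,\sH\psi\rangle$.
\end{itemize}
In particular $\w(A^*A)=0$ for $\w\in\mZ$ and $A\in\mI$.
\end{lemma}

\begin{proof}
We work in Fock space, which is a faithful representation. Suppose first that $A$ involves only the orbitals $m\le M$. We claim that
\begin{equation}\label{eq:star}
\|A\psi\|\le\sqrt\e\,\big(\gamma^{-1/2}\|A\|\langle\psi,H^{(M^2)}\psi\rangle^{1/2}+\|AP\|\|\psi\|\big).
\end{equation}
Let $t=\e^{-1/(2M^2)}$, and split $\mathbf L=\dG(L)=\mathbf L_\le+\mathbf L_>$ at the orbital $M$. For finite sets $I$ of orbitals $m>M$ put $K_I=t^{\mathbf L}\prod_{m\in I}(1-t^{2m})^{1/2}a_m$. The operators $t^{-\mathbf L_\le}K_I$ commute with $A$, and they are the Kraus operators of a loss channel on the outer orbitals. Hence
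\[
\|A\psi\|^2=\sum_I\|At^{-\mathbf L_\le}K_I\psi\|^2,\qquad \sum_I\|K_I\psi\|^2\le\|\psi\|^2 .
\]
Since $B_jK_I=t^jK_IB_j$, \eqref{eq:fockgap} gives
\[
\sum_I\|(1-P)K_I\psi\|^2\le\gamma^{-1}\langle\psi,H^{(M^2)}\psi\rangle .
\]
Next, $\|t^{-\mathbf L_\le}\|\le\sqrt\e$. The function $z\mapsto Az^{\mathbf L_\le}P$ is a polynomial of degree at most $M^2$, and on $|z|=1$ it equals $z^{-\mathbf L_>}APz^{\mathbf L}$. By the maximum principle, $\|At^{-\mathbf L_\le}P\|\le\sqrt\e\,\|AP\|$. Inserting $1=P+(1-P)$ to the left of $K_I$ proves \eqref{eq:star}. The choice $A=1-\Pi_M$ gives (a).

Now let $A\in\mI$. Apply \eqref{eq:star} to the conditional expectation of $A$ on the orbitals $m\le M$ and to a unit vector $\psi\in\operatorname{Ran}\Pi_{M^3}$. For such $\psi$ we have $\langle\psi,H^{(M^2)}\psi\rangle\le C\e^{-M/2}$. Thus for every $n$ there is $p$ with $\|A\Pi_M\|\le C\|A\|_p\jb M^{-n}$.

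Put $\Delta_M=\Pi_{M-1}-\Pi_M$. By (a), $\|\Delta_M\psi\|^2\le CM^{11}\langle\psi,\sH\psi\rangle$. For $A\in\mI$ we expand $A=\sum_M(A\Pi_{M-1})\Delta_M$. For $A\in\mD$ we expand $A=\sum_{M,M'}\Delta_MA\Delta_{M'}$, where $\|\Delta_MA\Delta_{M'}\|\le C\|A\|_p\max(M,M')^{-n}$. Taking $n=14$ gives (b). The tails of the double series give (c).
\end{proof}

\begin{lemma}\label{lem:laughlin}
There is a translation-invariant $\wL\in\mZ$ whose one-body density matrix is $\frac13\mathbf 1$ and which satisfies, for gauge-invariant $A$,
\begin{equation}\label{eq:neutral}
\wL(A^*[H,A])\ge\gamma\big(\wL(A^*A)-|\wL(A)|^2\big).
\end{equation}
Its GNS vector $\Omega$ is an eigenvector of every $Y\in\mB$.
\end{lemma}

\begin{proof}
For $Q=3(n-1)$ the Laughlin vector $\Psi_Q$ is the only $n$-particle zero mode on the sphere. It is rotation invariant, so its one-body density matrix is $n/(Q+1)$ times the identity. Let $\wL$ be a weak$^*$ limit point of these states. Suitably rescaled rotations converge strongly to $U_x$, so $\wL$ is translation invariant. Since $B_j^Q\to B_j$, it lies in $\mZ$.

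Let $A$ be a gauge-invariant polynomial in the orbitals $m\le M$. By Theorem~\ref{thm:input}, $\sum_j\|[B_j^Q,A]\Psi_Q\|^2$ is at least $\gamma$ times the variance of $A$. For $m\le M$ and large $Q$,
\[
|c^Q_{m,j-m}|^2=\frac{(2m-j)^2(2Q-1)}{j(2Q-j)}\binom Qm\binom Q{j-m}\binom{2Q}j^{-1}\le C_Mj^{M+1}2^{-j}.
\]
Dominated convergence gives \eqref{eq:neutral} for polynomials, and hence by continuity on $\mA_\infty$. If $Y\in\mB$, then $h_xY\in\mI$, so $h_xY\Omega=0$ for all $x$. The left side of \eqref{eq:neutral} then vanishes for $A=Y$.
\end{proof}

\subsection{Removing the interaction energy}\label{sec:cool}

\begin{proposition}\label{prop:cool}
There are $p$ and $C$ with the following property. Given a state $\w$, put $\mathsf e(x)=\int\jb{x-y}^{-8}\w(h_y)\,\dd y$. There is $\w^0\in\mZ$ such that, for all $x$ and $r\ge1$,
\begin{align}
|(\w^0-\w)(Y)|&\le C\|Y\|_{p,x}\,\mathsf e(x), &&Y\in\mB,\label{eq:cool1}\\
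|(\w^0-\w)(Y)|&\le C\|Y\|\Big(r^2\sup_{|y-x|\le2r}\mathsf e(y)^{1/2}+r^{-1}\Big), &&Y\in T_x\mA_r.\label{eq:cool2}
\end{align}
\end{proposition}

\begin{proof}
\emph{Step 1: a local generator.} For each $\theta>0$ we construct a quasi-local Lindblad generator $\mL_0$ with
\begin{equation}\label{eq:lyap}
\mL_0(H):=\int\mL_0(h_y)\frac{\dd y}\pi\le-h_0+3\theta\,\sH .
\end{equation}
Lemmas~\ref{lem:loss} and~\ref{lem:ideal}(a) provide, for large $M$, a quasi-local channel $\mE$ with $\mE(H)-H\le-\beta(1-\Pi_M)+C/M$. For $A=A^*\in\mD$ put
\[
\mL_A(X)=A\,\mE(X)A-\tfrac12(A^2X+XA^2).
\]
Then $\mL_A(H)=A(\mE(H)-H)A-\frac\ii2[A,\delta A]$. We use $\pm\ii[A,B]\le\beta A^2+\beta^{-1}B^2$ and Lemma~\ref{lem:ideal}(b),(c) to get
\begin{equation}\label{eq:LA}
\mL_A(H)\le-\tfrac\beta2\big(A^2-(\beta^{-1}\delta A)^2\big)+o(1)\,\sH\qquad(M\to\infty).
\end{equation}

Let $D_j=\beta^{-j}\delta^j\mF h_0\in\mD$. Because the bandwidth is $\beta/4$, we have $\|D_j\|_p\le C_p2^{-j}$, and so $D_j^2\le C4^{-j}\sH$. Next, insert $1=(1-\Pi_{M'})+\Pi_{M'}$ to the left of $D_0$, with $M'$ large. Lemma~\ref{lem:ideal}(a),(c) and the Cauchy--Schwarz inequality give $D_0\le\Lambda D_0^2+\theta\sH$ for some $\Lambda$. Choose $n$ with $\Lambda D_n^2\le\theta\sH$, and define
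\[
\mL_0=\ii[\mS h_0,\cdot\,]+\frac{2\Lambda}\beta\sum_{j<n}\mL_{D_j}.
\]
By \eqref{eq:filter}, $\ii[\mS h_0,H]=D_0-h_0$. The bounds \eqref{eq:LA} telescope, and \eqref{eq:lyap} follows once $M$ is large.

\emph{Step 2: decay of the local energy.} Put $\mL_x=T_x\mL_0T_x^{-1}$ and $\mL=\int\mL_x\,\dd x$. For $Y\in\mB$ we have $\mL_xY\in\mD$. Lemmas~\ref{lem:local} and~\ref{lem:ideal}(b) therefore give, for self-adjoint $Y\in\mB$ and some $p$,
\begin{equation}\label{eq:LY}
\pm\mL_xY\le C_\theta\jb{x-y}^{-11}\|Y\|_{p,y}\,T_x\sH .
\end{equation}
Let $v(y)=\jb{\epsilon(y-x_0)}^{-8}$ and $H_v=\int v(y)h_y\,\dd y/\pi$. For $\epsilon\le1$ we have $|v(y)-v(x)|\le C\epsilon\jb{x-y}^8v(x)$. By \eqref{eq:lyap} and \eqref{eq:LY},
\[
\mL_x(H_v)\le v(x)\big(-h_x+(3\theta+C_\theta\epsilon)T_x\sH\big).
\]
Also $\int v(x)T_x\sH\,\dd x\le CH_v$, with $C$ independent of $\epsilon$. Fixing first $\theta$ and then $\epsilon$ small, we obtain $\mL(H_v)\le-H_v$ for every $x_0$.

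The truncations $\int_{|x|\le R}\mL_x\,\dd x$ generate unital completely positive semigroups on the gauge-invariant observables. The evolved states are equicontinuous in time on $\mA_\infty$. A subsequential limit as $R\to\infty$ gives states $\w^t$ that start at $\w$ and satisfy $\partial_t\w^t(Y)=\w^t(\mL Y)$. Hence
\begin{equation}\label{eq:decay}
\w^t(T_x\sH)\le C\e^{-t}\mathsf e(x).
\end{equation}
Any limit point $\w^0$ as $t\to\infty$ lies in $\mZ$.

\emph{Step 3: the estimates.} Integrating \eqref{eq:LY} against \eqref{eq:decay} gives \eqref{eq:cool1}. For general $Y$, every term of $\mL_yY$ begins or ends with a factor from $\mD$. By the Cauchy--Schwarz inequality, $|\w^t(\mL_yY)|\le C\|Y\|\e^{-t/2}\mathsf e(y)^{1/2}$. If $Y\in T_x\mA_r$ and $|y-x|>2r$, then also $\|\mL_yY\|\le C\|Y\|\jb{x-y}^{-6}$. For these $y$ we take the geometric mean of the two bounds and use that $\mathsf e$ is bounded. Integration over $y$ and $t$ gives \eqref{eq:cool2}.
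\end{proof}

\subsection{Density waves and the shear flow}\label{sec:shear}

For a state $\w$ and $k\in\R$, define the amplitude $\hat\rho_\w(k)$ by
\begin{equation}\label{eq:rhohat}
\M_x\big[\e^{\ii kx_1}\w_x(\dG(g))\big]=\tr(g\,\e^{-\ii kR_1})\,\hat\rho_\w(k)
\end{equation}
for all trace-class $g$ on $\LL$. Such a number exists. Indeed, the left side is a bounded functional of $g$ that is multiplied by $\e^{-\ii ky_1}$ under $g\mapsto U_ygU_y^*$, and the $U_y$ act irreducibly. The \emph{hole density} is
\[
\eta(\w)=\tfrac13-\hat\rho_\w(0)=\tfrac13-\M_x\w(\varrho_x).
\]

\begin{lemma}\label{lem:incomp}
For $\w\in\mZ$ one has $\eta(\w)\ge0$. As $k\to0$ with $k\ne0$, one has $|\hat\rho_\w(k)|\le\eta(\w)+o(1)$, uniformly in $\w\in\mZ$.
\end{lemma}

\begin{proof}
Annihilation operators preserve zero modes, and an $n$-particle zero mode has angular momentum at least $\frac32n(n-1)$. Hence $a_{m_1}\cdots a_{m_n}P=0$ whenever $\sum m_i<\frac32n(n-1)$. It follows that the spectral projection of $\dG((M-L)_+)$ above $(M+\frac32)^2/6$ lies in $\mI$, since this number bounds $nM-\frac32n(n-1)$ for all $n$. With $g=(M-L)_+/\tr(M-L)_+$ we obtain $\w_x(\dG(g))\le\frac13+\frac1M$ for all $x$. Thus $\eta\ge0$.

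For $k\neq0$, apply \eqref{eq:rhohat} to the nonnegative function $\frac13+\frac1M-\w_x(\dG(g))$. This gives $|\tr(g\e^{-\ii kR_1})|\,|\hat\rho_\w(k)|\le\eta(\w)+\frac1M$. Let $k\to0$ and then $M\to\infty$.
\end{proof}

The next formula expresses that projected density waves generate translations \cite{GMP}. The derivative of $T_y$ in the direction $e_2$ is $\partial_2=\ii[\dG(R_1),\cdot\,]$. On gauge-invariant observables,
\[
[\dG(\e^{\ii kR_1}),\cdot\,]=k\,\partial_2+k^2\mR_k,\qquad
\mR_k=\big[\dG\big(k^{-2}(\e^{\ii kR_1}-1-\ii kR_1)\big),\cdot\,\big].
\]
By Lemma~\ref{lem:local}(a), the maps $\partial_2$ and $\mR_k$ are tame, uniformly in $|k|\le1$. Let $\beta_s$ be generated by an interaction $\int T_y(\Phi^y)\,\dd y/2\pi$, which may depend on $s$. Differentiate \eqref{eq:rhohat}, exchange the mean and the integral by \eqref{eq:transport}, and use
\[
\int\e^{\ii kx_1}U_xgU_x^*\,\frac{\dd x}{2\pi}=\tr(g\e^{-\ii kR_1})\,\e^{\ii kR_1}.
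\]
The result is
\begin{equation}\label{eq:flow}
\ii\,\partial_s\hat\rho_{\w\circ\beta_s}(k)=\M_y\Big[\e^{\ii ky_1}(\w\circ\beta_s)_y\big(k\,\partial_2\Phi^y+k^2\mR_k\Phi^y\big)\Big].
\end{equation}
In particular, $\eta$ is conserved. If all $\Phi^y$ lie in $\mB$, then $\beta_s$ preserves $\mI$, and hence $\mZ$.

\begin{lemma}[Shear flow]\label{lem:shear}
Let $\sA_s=\operatorname{diag}(\e^{-s},\e^s)$. There are a one-parameter group $\alpha_s$ of automorphisms preserving $\mA_\infty$, and an observable $\Xi$, with the following properties.
\begin{itemize}
\item[(a)] $\alpha_sT_x=T_{\sA_sx}\alpha_s$. The map $\w\mapsto\w\circ\alpha_s$ preserves $\mZ$ and $\eta$.
\item[(b)] With $k_s=\e^{-s}k$,
\[
\ii\,\partial_s\big[\hat\rho_{\w\circ\alpha_s}(k_s)\big]=k_s^2\,\M_y\big[\e^{\ii k_sy_1}(\w\circ\alpha_s)_y(\mR_{k_s}\Xi)\big].
\]
\item[(c)] Let $\alpha=\alpha_{\log2}$. For $Y\in\mA_r$, $r,r'\ge1$ and every $n$,
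\[
\|\alpha Y-\E_{2r+r'}\alpha Y\|\le C_n\,r^C(r')^{-n}\|Y\|.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $q=\frac12(R_1R_2+R_2R_1)$, and let $\sigma_s$ be the automorphism induced by $\e^{\ii sq}$. Then $\sigma_sT_x=T_{\sA_sx}\sigma_s$. The operator $\e^{\ii sq}$ maps the coherent state at $x$ to a Gaussian centered at $\sA_sx$. By Lemma~\ref{lem:support}, $\sigma_s$ is tame for bounded $s$. From \eqref{eq:rhohat} and the invariance of $\M$ under $\sA_s$ we get
\begin{equation}\label{eq:squeeze}
\hat\rho_{\w\circ\sigma_s}(\e^{-s}k)=\hat\rho_\w(k).
\end{equation}

Put $\dot h=\ii[\dG(q),h_0]$, $\Xi=2\mS\dot h$ and $K=\int T_y\Xi\,\dd y/2\pi$. Since $\det\sA_s=1$, the derivative of $\sigma_s(H)$ at $s=0$ is $\dot H=\int T_y\dot h\,\dd y/\pi$. On each $n$-particle space, $H$, $\dot H$ and $K=\mS\dot H$ are bounded, and
\[
\ii[\dG(q)+K,H]=\dot H-\ii[H,\mS\dot H]=\mF\dot H .
\]
The right side commutes with $P$, and $P\dot HP=0$. By \eqref{eq:fockgap}, $\pm\mF\dot H\le C_nH$ on that space. Gronwall's inequality now shows that $\e^{\ii s(\dG(q)+K)}$ preserves $\ker H$.

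Let $\alpha_s$ be conjugation by this unitary. In the interaction picture $\alpha_s=\beta_s\sigma_s$, where $\beta_s$ is generated by the translation-invariant interaction $\int T_y(\sigma_s\Xi)\,\dd y/2\pi$. So $\alpha_s$ preserves $\mA_\infty$ and $\mI$, and (a) follows. For (b), write $\alpha_{s+u}=\alpha_s\beta_u\sigma_u$ and apply \eqref{eq:squeeze} and \eqref{eq:flow} at $u=0$. The term with $\partial_2\Xi$ is the mean of a $y_2$-derivative, so it vanishes.

Finally, let $\varphi_x=U_x\phi_0$. Up to a phase, $\alpha^{-1}a(\varphi_x)$ is the translate of $\alpha^{-1}a_0$ to the point $\sA_{\log 2}^{-1}x$, whose modulus is at least $|x|/2$. Thus the graded commutators of $\alpha Y$ with $a(\varphi_x)$ and $a^*(\varphi_x)$ are $O(r^C\jb{|x|-2r}^{-n}\|Y\|)$ for $|x|\ge2r$. Lemma~\ref{lem:support} gives (c).
\end{proof}

\subsection{Zero modes with few quasiholes}\label{sec:few}

Write $\|\cdot\|_{(r)}$ for the norm of a functional on the gauge-invariant part of $\mA_r$.

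\begin{proposition}\label{prop:few}
There are $p$ and $C$ such that, for all $\w\in\mZ$ and $r\ge1$,
\[
\M_x\|\w_x-\wL\|_{(r)}\le Cr^p\,\eta(\w).
\]
\end{proposition}

\begin{proof}
Fix $\bar\eta>0$ and let $\mZ'=\{\w\in\mZ:\eta(\w)<\bar\eta\}$. With $p$ to be chosen, put
\[
F=\sup_{\w\in\mZ'}\sup_{r\ge1}r^{-p}\,\M_x\|\w_x-\wL\|_{(r)}\le2 .
\]
It suffices to show $F\le C\bar\eta$. Constants may depend on $p$ but not on $\bar\eta$. Decomposing $Z$ with the dyadic conditional expectations $\E_{2^j}$ shows that, for $\w\in\mZ'$,
\begin{equation}\label{eq:F}
f_\w(x):=\sup_{\|Z\|_{p+1}\le1}|(\w_x-\wL)(Z)|\quad\text{satisfies}\quad \M f_\w\le CF .
\end{equation}

\emph{Step 1: density waves are small.} Let $\w\in\mZ'$ and $0<k\le1$. In Lemma~\ref{lem:shear}(b) we may subtract the constant $\wL(\mR_{k_s}\Xi)$, because $\e^{\ii k_sy_1}$ has mean zero. Since $\w\circ\alpha_s\in\mZ'$, \eqref{eq:F} bounds the derivative by $Ck^2\e^{-2s}F$. Integrate over $s\ge0$ and apply Lemma~\ref{lem:incomp} at $s=\infty$. This gives
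\begin{equation}\label{eq:step1}
|\hat\rho_\w(k)|\le\bar\eta+Ck^2F .
\end{equation}

\emph{Step 2: inhomogeneity produces density waves.} Put
\[
\Theta_r=\sup_{\w\in\mZ'}\M_y\|\partial_{y_2}\w_y\|_{(r)} .
\]
Given $\w\in\mZ'$, choose self-adjoint $Y^y\in\mA_r$ with $\|Y^y\|\le1$ and $\w_y(\partial_2Y^y)=\|\partial_{y_2}\w_y\|_{(r)}$. The sign of the density matrix of the functional is a measurable choice. All translates of $\w$ lie in $\mZ$, so $\w_y(\partial_2\mF Y^y)=\w_y(\partial_2Y^y)$.

Let $\beta_s$ be generated by $\Phi=\int T_y(\Phi^y)\,\dd y/2\pi$ with $\Phi^y=\cos(ky_1)\mF Y^y\in\mB$. Then $\w\circ\beta_s\in\mZ'$. Consider the observables
\[
\mR_k\mF Y^y\qquad\text{and}\qquad T_y^{-1}[\Phi,T_y\partial_2\mF Y^y].
\]
By Lemma~\ref{lem:local}, their $\|\cdot\|_{p+1}$-norms are at most $Cr^{p+d'}$, where $d'$ does not depend on $p$. They are commutators with elements of $\mB$, or integrals of such, so they vanish in $\wL$ by Lemma~\ref{lem:laughlin}. The first one is the error term in \eqref{eq:flow}. The second one controls the $s$-derivative of the main term. Integrating \eqref{eq:flow} and using \eqref{eq:F}, we find
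\[
\ii\big(\hat\rho_{\w\circ\beta_s}(k)-\hat\rho_\w(k)\big)
=sk\,\M_y\big[\e^{\ii ky_1}\cos(ky_1)\|\partial_{y_2}\w_y\|_{(r)}\big]+O\big((s^2k+sk^2)r^{p+d'}F\big).
\]
Take the real part. Repeat the argument with $\sin$ in place of $\cos$, take the imaginary part, and add. We bound the left sides by \eqref{eq:step1} and choose $k=s^2$. This gives
\begin{equation}\label{eq:step2}
\Theta_r\le C\big(s^{-3}\bar\eta+s\,r^{p+d'}F\big),\qquad 0<s\le1 .
\end{equation}

\emph{Step 3: gluing without new holes.} We show that, for $\w\in\mZ'$ and $\ell\ge r$,
\begin{equation}\label{eq:step3}
\M_x\|\w_x-\wL\|_{(r)}\le C\big(\ell\,\Theta_r+\ell^{-1}F\big).
\end{equation}
Divide the plane into horizontal stripes of width $32\ell$, colored alternately black and white. Call a point \emph{good} if its distance from the boundary lines is at least $8\ell$. Let $\sA=\sA_{\log2}$. The map $\sA^n$ sends this pattern to one with stripes of width $32\cdot2^n\ell$, whose boundary lines we call \emph{walls}.

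View $\LL$ as a subspace of $L^2(\R^2)$, and extend $\w\circ\alpha^{-n}$ and $\wL\circ\alpha^{-n}$ by leaving $\LL^\perp$ empty. Restrict the first state to the wide black stripes and the second to the wide white stripes. Take the product of these even states and restrict it to the algebra over $\LL$. By Lemma~\ref{lem:support}, the function $\mathsf e$ of this state satisfies $\mathsf e(y)\le C\jb{\operatorname{dist}(y,\text{walls})}^{-6}$. Let $\zeta\in\mZ$ be the state that Proposition~\ref{prop:cool} assigns to it. By \eqref{eq:cool2} and Lemma~\ref{lem:support}, for $\rho\ge1$,
\begin{equation}\label{eq:paste}
|(\zeta-\w\circ\alpha^{-n})(Y)|\le C\|Y\|/\rho\quad\text{if }Y\in T_x\mA_\rho\text{ and }\operatorname{dist}(x,\text{walls})\ge\tfrac83\rho,
\end{equation}
for $x$ in a wide black stripe. The same holds with $\wL$ in the white stripes.

Let $\tilde\zeta$ be the state obtained by exchanging the colors. Applying \eqref{eq:paste} to $Y=\varrho_x$ shows that $\eta(\zeta)+\eta(\tilde\zeta)=\eta(\w)+o(1)$ as $n\to\infty$. Both terms on the left are nonnegative. Hence, for large $n$, the state $\zeta$ and all its images under the shear flow belong to $\mZ'$.

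We now compare $\w'=\zeta\circ\alpha^n$ with $\w$ and $\wL$. Put $r_0=\ell$ and $r_{j+1}=2r_j+(3/2)^j\ell$, so that $r_j\le3\cdot2^j\ell$. For $Y_0\in\mA_r$ with $\|Y_0\|\le1$, define $Y_{j+1}=\E_{r_{j+1}}\alpha Y_j$ and $Z_j=\alpha Y_j-Y_{j+1}$. Lemma~\ref{lem:shear}(c), with a large exponent, gives $\|Z_j\|_{p+1}\le C2^{-j}\ell^{-1}$. Moreover,
\[
\alpha^nT_xY_0=T_{\sA^nx}Y_n+\sum_{j<n}\alpha^{n-1-j}T_{\sA^{j+1}x}Z_j .
\]
If $x$ is good and black, \eqref{eq:paste} applies to the first term with $\rho=3\cdot2^n\ell$. Therefore
\[
\|\w'_x-\w_x\|_{(r)}\le C2^{-n}+\frac C\ell\sum_{j<n}2^{-j}\big(f_{\zeta\circ\alpha^{n-1-j}}+f_{\w\circ\alpha^{-1-j}}\big)(\sA^{j+1}x).
\]
By \eqref{eq:F}, the mean of the right side is at most $C2^{-n}+CF/\ell$. The point $x+32\ell e_2$ is good and white, and there the same estimate compares $\w'$ with $\wL$. In addition,
\[
\M_x\|\w'_x-\w'_{x+32\ell e_2}\|_{(r)}\le32\ell\,\Theta_r .
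\]
Letting $n\to\infty$ proves \eqref{eq:step3} with the mean restricted to the good black points. Four vertical shifts of this set cover the plane, so \eqref{eq:step3} follows.

\emph{Step 4: closing the estimate.} For $\Lambda\ge1$, take $\ell=\Lambda r$ and $s=\Lambda^{-2}r^{-1-d'}$ in \eqref{eq:step2} and \eqref{eq:step3}. Then
\[
\M_x\|\w_x-\wL\|_{(r)}\le C\Lambda^7r^{4+3d'}\bar\eta+C\Lambda^{-1}r^pF .
\]
Choose an integer $p\ge4+3d'$ and then $\Lambda=2C$. We obtain $F\le C'\bar\eta+F/2$.
\end{proof}

\subsection{Rigidity of the Laughlin state}\label{sec:concl}

Proposition~\ref{prop:few} contains the uniqueness statement of Theorem~\ref{thm:LLL}.

Let $\w$ be any state, put $e=\M_x\w(h_x)$, and let $\w^0$ be given by Proposition~\ref{prop:cool}. The dynamics conserves $\eta$, so $\M_x\w(\varrho_x)=\M_x\w(\mF\varrho_x)$, and likewise for $\w^0$. Thus \eqref{eq:cool1} gives
\[
0\le\eta(\w^0)\le\eta(\w)+C_0e .
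\]
Let $G_x=h_x/\pi-\bar\mu\varrho_x/2\pi$ with $0<\bar\mu\le1/C_0$. Then
\begin{equation}\label{eq:excess}
2\pi\,\M_x(\w-\wL)(G_x)=2e+\bar\mu\,\eta(\w)\ge e+\bar\mu\,\eta(\w^0).
\end{equation}

Now let $W$ be an interaction with $W_x\Omega=0$. By \eqref{eq:sobolev},
\[
W_x\le Y_x:=C\mF\big(|W_x|+|\delta W_x|\big)\in\mB .
\]
We have $\wL(Y_x)=0$, because $\delta(W_x)\Omega=0$ too. Propositions~\ref{prop:cool} and~\ref{prop:few} and Lemma~\ref{lem:local} give, for some $p$,
\[
\M_x\w(W_x)\le\M_x\w(Y_x)\le C\|W\|_p\big(e+\eta(\w^0)\big).
\]
Together with \eqref{eq:excess}, this is \eqref{eq:peierls} with $\kappa=C/\bar\mu$.

Put $\bar\mu_0=\min\{\gamma,1/(2C_0)\}$. Decompose the GNS space of $\wL$ into eigenspaces of the relative particle number $\hat N$. We have $\hat H\ge0$, since $\wL\in\mZ$. Lemma~\ref{lem:dilute} with $W=0$ gives $\hat H\ge2\bar\mu_0\hat N$. Hence for $\bar\mu\le\bar\mu_0$ the operator $\hat H-\bar\mu\hat N$ is at least $\bar\mu$ on every sector with $\hat N\neq0$. On the sector $\hat N=0$ it is at least $\gamma$ on $\Omega^\perp$, by \eqref{eq:neutral}. This proves Theorem~\ref{thm:LLL}.\qed

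\section{Proof of Theorem \ref{thm:gap}}\label{sec:lattice}

We use the stability of rigid pairs twice. The first application is inside the Landau level, with constants independent of $b$. The second is on the lattice, where the constants grow polynomially in $1/\lambda$. For this reason we decouple the lowest band to high order in between.

\subsection{Stability of rigid ground states}

The argument combines the spectral flow \cite{HW,BMNS} with a relative bound, as in \cite{MZ,DS,Stab}. It applies both on the lattice and in the Landau level.

\begin{proposition}\label{prop:stab}
For each $p$ there are $p'$ and $C$ with the following property. Let $(G,\w)$ be rigid with constants $(g,\kappa,p)$, let $\Lambda\ge\max\{2,1/g,\kappa,\|G\|_{p'}\}$, and let $V'$ be an interaction with $\|V'\|_{p'}\le\Lambda^{-C}$. Then $G+V'$ has a locally unique gapped ground state $\w\circ\alpha$ with gap $g/2$, where $\alpha$ is generated by a continuous path of interactions.

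If $G$, $\w$ and $V'$ are invariant under a common lattice of translations, then so are these interactions, and $(G+V',\w\circ\alpha)$ is rigid with constants $(g/2,\Lambda^C,p')$.
\end{proposition}

\begin{proof}
First restrict $V'$ to a bounded set of points $x$, so that it is a bounded operator. Put $\hat G_s=\hat G+sV'$ for $0\le s\le1$, and let $\mF_s,\mS_s$ be its filters of bandwidth $g/4$. Let $K_s=\mS_sV'$, let $\partial_s\mathcal U_s=-\ii K_s\mathcal U_s$ with $\mathcal U_0=1$, and put $\alpha_s=\mathcal U_s^*(\cdot)\,\mathcal U_s$. By \eqref{eq:filter},
\[
\partial_s(\mathcal U_s^*\hat G_s\mathcal U_s)=\alpha_s\mF_sV'.
\]
As long as the gap of $\hat G_s$ remains at least $g/4$, its ground state is $\mathcal U_s\Omega$ \cite{BMNS}. This vector is then an eigenvector of every $\mF_sV'_x$. Up to a constant, therefore, $\mathcal U_s^*\hat G_s\mathcal U_s=\hat G+W$, where
\[
W_x=\int_0^s\big(\alpha_u\mF_uV_x'-\w(\alpha_u\mF_uV_x')\big)\dd u,\qquad W_x\Omega=0 .
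\]

Rescale time in Lemma~\ref{lem:local}(b). In each of the finitely many norms that we need, the filters then cost at most a fixed power of $\Lambda$. For suitable $p'$ and $C$, the generator $K_s$ has norm at most one in these norms, and $\|W\|_p\le1/(2\kappa)$. Lemma~\ref{lem:dilute} gives $\hat G+W\ge\hat G/2$, so the gap is at least $g/2$. By continuity of the spectrum in $s$, this holds up to $s=1$.

Now remove the restriction on $V'$. The automorphisms and the terms $W_x$ converge, and the gap inequality passes to the limit. In the periodic case, \eqref{eq:transport} gives, for every state $\w'$,
\[
\partial_s\,\M_x\w'\big(\alpha_s(G_x+sV'_x)\big)=\M_x\w'(\alpha_s\mF_sV_x').
\]
With $\alpha=\alpha_1$, integration and \eqref{eq:peierls} yield
\[
\M_x(\w'-\w)\big(\alpha(G_x+V_x')\big)=\M_x(\w'-\w)(G_x+W_x)\ge\tfrac12\M_x(\w'-\w)(G_x).
\]
Finally, $\alpha$ maps observables that annihilate the new ground state to observables that annihilate $\Omega$. So \eqref{eq:peierls} carries over.
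\end{proof}

The same proposition is available at filling $2/3$. The antilinear automorphism $a(f)\mapsto a^*(f)$ commutes with all $T_x$ and $\E_r$. It maps $h_0$ to $h_0-a_0^*a_0-a_1^*a_1+1$, and hence maps $H-\bar\mu N$ to $H-(4-\bar\mu)N$, up to a constant and the equivalence $\simeq$ of Appendix~\ref{app:mean}. Let $\w_{1/3}=\wL$, and let $\w_{2/3}$ be its image. For $\bar\mu\in I_\nu$ the pair $(H-\bar\mu N,\w_\nu)$ is rigid with constants $(\bar\mu_1,C/\bar\mu_1,p)$. The state $\w_\nu$ is translation invariant and has one-body density matrix $\nu\mathbf 1$.

\subsection{The lowest Hofstadter band}

For $y\in\Z^2$ let $U_y^b=\e^{-\ii\sqrt b\,y_1R_2}\e^{\ii\sqrt b\,y_2R_1}$, which equals $U_{\sqrt b\,y}$ up to a phase. For a Schwartz vector $\chi\in\LL$, define $J_\chi:\LL\to\ell^2(\Z^2)$ by
\[
(J_\chi f)(y)=\sqrt{b/2\pi}\;\langle U^b_y\chi,f\rangle .
\]
The Weyl relations show that $J_\chi$ intertwines $U_y^b$ with the one-body magnetic translation that induces $T^b_y$. They also give
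\begin{equation}\label{eq:intertwine}
\hb J_\chi=J_{\hat h\chi},\qquad \sqrt b\,y_jJ_\chi=J_\chi R_j-J_{R_j\chi},
\end{equation}
where $\hat h=-2\cos(\sqrt bR_1)-2\cos(\sqrt bR_2)$ is Harper's operator. The following is a form of its standard semiclassical analysis \cite{HS}.

\begin{lemma}\label{lem:band}
Fix $n_1\ge2$. For small $b$ there is a unit vector $\chi$, with $\chi=\phi_0+O(b)$ in the Schwartz topology, such that $J=J_\chi$ is an isometry. With $\pp=JJ^*$, one has $\hb-E(b)=\mathfrak k+\mathfrak r$, where
\[
\mathfrak k=\pp^\perp(\hb-E(b))\pp^\perp\ge b\,\pp^\perp,\qquad |\mathfrak r(y,z)|\le C_k\,b^{n_1}\jb{\sqrt b(y-z)}^{-k}\quad\text{for all }k .
\]
\end{lemma}

\begin{proof}
The Taylor expansion of $\hat h$ begins with $-4+b(2L+1)$. Rayleigh--Schr\"odinger theory gives a number $E=-4+b+O(b^2)$ and a unit vector $\chi_0=\phi_0+O(b)$, in the span of a fixed finite set of orbitals, such that $(\hat h-E)\chi_0=O(b^{n_1})$ in every Schwartz seminorm. Poisson summation, in the form of Janssen's representation \cite[Section 7.2]{Gro}, gives
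\[
S:=J_{\chi_0}^*J_{\chi_0}=\sum_{z\in(2\pi/\sqrt b)\Z^2}\langle\chi_0,U_z^*\chi_0\rangle\,U_z .
\]
These $U_z$ commute with all $U_y^b$, and the coefficients are $O(\e^{-|z|^2/8})$. Thus $S-1=O(b^\infty)$ in the Banach algebra of such series with weight $\e^{|z|}$. Put $\chi=S^{-1/2}\chi_0=\chi_0+O(b^\infty)$. Then $J=J_{\chi_0}S^{-1/2}$ is an isometry, and the same representation for $\chi$ gives $\|\chi\|=1$. By \eqref{eq:intertwine}, the kernel of $(\hb-E)\pp$ obeys the bound claimed for $\mathfrak r$.

It remains to show that $\hb+4+2b\pp\ge(3-o(1))b$. This implies $E(b)=E+O(b^{n_1})$ and the bound on $\mathfrak k$. IMS localization on the scale $\ell/\sqrt b$ costs $O(b/\ell)$. After a magnetic translation it is therefore enough to consider unit vectors $f_b$ supported in $|y|\le C\ell/\sqrt b$, with $\langle f_b,(\hb+4)f_b\rangle\le3b$. The bilinear interpolations of $\xi\mapsto b^{-1/2}f_b(\xi/\sqrt b)$ are bounded in $H^1$, so a subsequence converges in $L^2$ to a unit vector $f$. The rescaled kernel of $\pp$ converges to that of the projection $\pp_0$ onto the lowest level of $\mathfrak h_0=(-\ii\partial_1-\xi_2)^2-\partial_2^2$. By lower semicontinuity,
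\[
\liminf b^{-1}\langle f_b,(\hb+4+2b\pp)f_b\rangle\ge\langle f,(\mathfrak h_0+2\pp_0)f\rangle\ge3 .
\]
Let $\ell\to\infty$.
\end{proof}

Let $\iota(a(f))=a(Jf)$ embed the Landau-level algebra into the lattice algebra. Its left inverse $\V(A)=\Gamma(J)^*A\Gamma(J)$ is the expectation in the vacuum of the higher bands. For graded commutators,
\[
[\iota A,a_y]=\iota[A,a(J^*\delta_y)],\qquad [\V A,a(f)]=\V[A,a(Jf)].
\]
By Lemma~\ref{lem:support}, both maps are tame, with $y$ corresponding to $\sqrt b\,y$ and with constants polynomial in $1/b$.

We can now compute the projected repulsion. The two-particle vector annihilated by $\V(a_{e_j}a_0)$ is $\frac b{2\pi}\chi\wedge(U^b_{e_j}-1)\chi$. Up to a phase it equals $\frac{b^{3/2}}{2\sqrt2\,\pi}\big(\phi_0\wedge\phi_1+O(\sqrt b)\big)$. Hence, in every decay norm,
\begin{equation}\label{eq:projV}
\V(V_0)=\frac{b^3}{4\pi^2}\big(h_0+O(\sqrt b)\big).
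\end{equation}

Let $n_y^\perp=a^*(\pp^\perp\delta_y)a(\pp^\perp\delta_y)$ and $N^\perp=\sum_yn_y^\perp$. Let $\Pi$ project onto $\ker N^\perp$ in the lattice Fock space.

\begin{lemma}\label{lem:high}
There are $p$ and $C$ such that every self-adjoint gauge-invariant $Z\in\mA_\infty$ with $Z\Pi=0$ satisfies $\pm Z\le b^{-C}\|Z\|_p\sum_y\jb y^{-3}n_y^\perp$.
\end{lemma}

\begin{proof}
The isometry $f\mapsto(\pp f,\pp^\perp f)$ embeds the system into a lattice with two orbitals per site. As above, the embedding is tame with polynomial constants. The image $Z'$ of $Z$ annihilates all vectors in which the second orbitals are empty. Let $\pi_r$ project onto the vectors in which they are empty for $|y|\le r$. Then $\|Z'\pi_r\|\le2\|Z'-\E_rZ'\|$ and $1-\pi_r\le\sum_{|y|\le r}n_y'$, where $n'_y$ is the occupation of the second orbital. Expand $Z'$ on both sides in the differences $\pi_{r-1}-\pi_r$, with $\pi_{-1}=1$, as in the proof of Lemma~\ref{lem:ideal}(b). This bounds $\pm Z'$ by $b^{-C}\|Z\|_p\sum_y\jb y^{-3}n_y'$. Compression to the original Fock space turns $n_y'$ into $n_y^\perp$.
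\end{proof}

\subsection{Elimination of the higher bands}\label{sec:SW}

Put $\varepsilon=\lambda b^2/4\pi$ and $\mu=E(b)+\bar\mu\varepsilon$ with $\bar\mu\in I_\nu$. With $H^\perp=\dG(\mathfrak k)$,
\[
H_{(b,\mu,\lambda)}\simeq H^\perp+\lambda V-\bar\mu\varepsilon N+\dG(\mathfrak r).
\]
All lattice interactions below are $T^b$-invariant. We write $\widetilde O(t)$ for an interaction of norm at most $Cb^{-C'}t$ in each of the finitely many decay norms that are used. The exponents $C'$ do not depend on $n_1$, $s_1$ or $\bar\mu_1$. Two integers $n$ and $n_1$ are fixed in Section~\ref{sec:final}. We take $s_0$ so large, depending on $n$, that all factors $b^{-C'}$ are at most $\lambda^{-1/4}$.

We perform a local Schrieffer--Wolff transformation \cite{DFFR}. Let $\mF,\mS$ now be the filters of $H^\perp$ with bandwidth $b$. Since $H^\perp\ge bN^\perp$ and $H^\perp\Pi=0$, the operator $\mF A$ commutes with $\Pi$, and $\V\mF A=\V A$.

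Suppose we have reached $H^\perp+D+V'$, where each $D_y$ commutes with $\Pi$, $D=\widetilde O(\lambda)$ and $V'=\widetilde O(\lambda^j)$. Initially $j=1$, $D=0$ and $V'=\lambda V$. Let $\tau_u$ be the dynamics generated by $\mS V'$. By \eqref{eq:filter}, $\ii[\mS V',H^\perp]\simeq\mF V'-V'$. Therefore
\[
\tau_1(H^\perp+D+V')\simeq H^\perp+(D+\mF V')+V'',
\]
where, by Lemma~\ref{lem:local},
\[
V''=(\tau_1-1)(D+V')+\int_0^1(\tau_u-1)(\mF V'-V')\,\dd u=\widetilde O(\lambda^{j+1}).
\]
Also $\tau_1(N)\simeq N$. After $n-1$ steps we have an automorphism $\alpha^{\mathrm{SW}}$ with
\begin{equation}\label{eq:SW}
\alpha^{\mathrm{SW}}(H_{(b,\mu,\lambda)})\simeq G_2+\widetilde O(\lambda^n+b^{n_1}),\qquad G_2=H^\perp+D-\bar\mu\varepsilon N .
\end{equation}
Here $D=\lambda\mF V+\widetilde O(\lambda^2)$, and every $D_y$ commutes with $\Pi$.

Define an interaction in the Landau level by
\[
G_{1,x}=b^{-1}\V(D_{\lfloor x/\sqrt b\rfloor})-\bar\mu\varepsilon\varrho_x/2\pi .
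\]
It is invariant under $\sqrt b\,\Z^2$. By \eqref{eq:projV} and the smoothness of $x\mapsto h_x$,
\[
\|\varepsilon^{-1}G_1-(H-\bar\mu N)\|_{p'}\le C\sqrt b+C\lambda^{1/2}.
\]
For small $b$, Proposition~\ref{prop:stab} applies with constants independent of $b$. It gives a state $\w_1=\w_\nu\circ\alpha^{(1)}$ such that $(G_1,\w_1)$ is rigid with constants $(\bar\mu_1\varepsilon/2,C/\varepsilon,p_1)$, where $p_1$ is absolute.

\begin{lemma}\label{lem:G2}
Let $\w_2=\w_1\circ\V$. For small $b$, the pair $(G_2,\w_2)$ is rigid with constants $(\bar\mu_1\varepsilon/2,\lambda^{-2},p_2)$, where $p_2$ is absolute.
\end{lemma}

\begin{proof}
We have $G_2\simeq\iota(G_1)+H^\perp+Z$ with $Z_y=D_y-\iota\V D_y-\bar\mu\varepsilon n_y^\perp$. Here $Z_y\Pi=0$ and $Z=\widetilde O(\lambda)$. By Lemma~\ref{lem:high}, $\pm Z\le\frac b2N^\perp$ holds both for spatial means and as forms in the GNS space of $\w_2$. That space is the graded tensor product of the GNS space of $\w_1$ with the Fock space of the higher bands. So $\hat G_2\ge\hat G_1+\frac b2N^\perp$, which gives the gap. For any state $\w'$ we also get
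\begin{equation}\label{eq:G2}
\M_y(\w'-\w_2)(G_{2,y})\ge b\,\M_x(\w'\circ\iota-\w_1)(G_{1,x})+\tfrac b2\,\M_y\w'(n_y^\perp).
\end{equation}

Let each $W_y$ annihilate the GNS vector of $\w_2$. Arguing as for \eqref{eq:sobolev}, we obtain
\[
W_y\le Y_y:=C\int_0^{2\pi}\e^{\ii tN^\perp}\big(|W_y|+|[N^\perp,W_y]|\big)\e^{-\ii tN^\perp}\dd t .
\]
The operator $Y_y$ is positive, commutes with $\Pi$, and vanishes in $\w_2$. Thus $\V Y_y$ annihilates the GNS vector of $\w_1$, and $(Y_y-\iota\V Y_y)\Pi=0$. Bound $\M_y\w'(\iota\V Y_y)$ by the rigidity of $(G_1,\w_1)$, and bound the remainder by Lemma~\ref{lem:high}. With \eqref{eq:G2} this gives \eqref{eq:peierls}, with $\kappa\le Cb^{-C'}/\lambda\le\lambda^{-2}$.
\end{proof}

\subsection{Existence, uniqueness and continuity}\label{sec:final}

Let $p_2'$ and $C_2$ be the constants that Proposition~\ref{prop:stab} assigns to $p_2$ on the lattice. They are absolute. Choose integers $n\ge2C_2+1$ and $n_1\ge ns_1$. Then fix $s_0$ as in Section~\ref{sec:SW}, and finally take $b_0$ small. With $\Lambda=\lambda^{-2}$, the remainder in \eqref{eq:SW} has $\|\cdot\|_{p_2'}$-norm at most $C\lambda^{n-1/4}\le\Lambda^{-C_2}$. Proposition~\ref{prop:stab} yields an automorphism $\alpha^{(2)}$, and we put
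\begin{equation}\label{eq:state}
\w=\w_\nu\circ\alpha^{(1)}\circ\V\circ\alpha^{(2)}\circ\alpha^{\mathrm{SW}} .
\end{equation}
This state is $T^b$-invariant. By \eqref{eq:SW}, the pair $(H_{(b,\mu,\lambda)},\w)$ is rigid with gap $\bar\mu_1\varepsilon/4$. Statement (iii) is now another application of Proposition~\ref{prop:stab}.

For uniqueness, let $\w'$ be a $T^b$-invariant ground state, and assume first that it is gauge invariant. The ground state inequality says that no local channel lowers the energy of $\w'$. Apply this to the channel that replaces the state in a large box by $\w$. It follows that $\overline{\w'}(H_{(b,\mu,\lambda)})\le\overline\w(H_{(b,\mu,\lambda)})$. Let $A\in\mA_\infty$ be self-adjoint and gauge invariant, and let $\mF$ be a filter of $H_{(b,\mu,\lambda)}$ with bandwidth below the gap. The translates of $\pm(\mF A-\w(A))$ annihilate $\Omega$. So \eqref{eq:peierls} gives $\w'(\mF A)=\w(A)$. Ground states are stationary, hence $\w'=\w$. For general $\w'$ this shows that its gauge average is $\w$, and $\w'=\w$ because $\w$ is pure. This proves (i).

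For local $A$, both $[H_{(b,\mu,\lambda)},A]$ and $T^b_yA$ are norm-continuous in the parameters. Along a sequence that converges in $\mP_\nu$, every weak$^*$ limit point of the states is therefore a $T^b$-invariant ground state. Uniqueness gives (ii).\qed

\section{Proof of Theorem \ref{thm:hall}}\label{sec:hall}

Let $\w^{(0)}=\w_\nu\circ\V$. Its one-body density matrix is $\nu\pp$, and $\pp(y,y)=b/2\pi$. Applying $\iota$ to the generator of $\alpha^{(1)}$ moves this automorphism past $\V$ in \eqref{eq:state}. So $\w$ is the endpoint of a path $\w^{(s)}=\w^{(0)}\circ\alpha_s$, generated by a piecewise continuous family $K_s$ of periodic interactions. Such a path conserves the density, which is therefore $\nu b/2\pi$.

The constancy of $\sigma^{\mathrm H}$ along the path is the Chern--Simons lemma of \cite{WMMMT}. We recall the argument in a form that needs no Hamiltonian. Write $\{A,B\}=\ii[A,B]$. Identify a periodic interaction with its term at the origin, modulo convergent sums of differences $A-T^b_yA$. Periodic states vanish on such differences. In this quotient $\{\cdot,\cdot\}$ is a Lie bracket, and the $\{X_j,\cdot\}$ are commuting derivations.

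Say that a periodic interaction $Y_j$ \emph{compensates} $X_j$ in a periodic state if the state is invariant under the derivation $X_j-Y_j$. Then $\{X_j-Y_j,Z\}$ has zero expectation per site for every periodic $Z$. Since $X_j^{\mathrm{OD}}$ compensates $X_j$ in $\w$, any $Y_1$ that compensates $X_1$ in $\w$ satisfies
\begin{equation}\label{eq:sigmaY}
\sigma^{\mathrm H}=\overline\w\{X_2^{\mathrm{OD}},X_1\}=\overline\w\{X_2^{\mathrm{OD}},Y_1\}=\overline\w\{X_2,Y_1\}.
\end{equation}

Let $Y_1^0$ compensate $X_1$ in $\w^{(0)}$, and define
\[
Y_1^s=\alpha_s^{-1}\Big(Y_1^0+\int_0^s\alpha_u\{K_u,X_1\}\,\dd u\Big),\qquad D^s=X_1-Y_1^s .
\]
As derivations, $\alpha_s(D^s)=D^0$. Hence $Y_1^s$ compensates $X_1$ in $\w^{(s)}$, and $\partial_sY_1^s=\{K_s,D^s\}$. By the Jacobi identity,
\begin{align*}
\partial_s\,\overline{\w^{(s)}}\{X_2,Y_1^s\}
&=\overline{\w^{(s)}}\big(\{X_2,\{K_s,D^s\}\}-\{K_s,\{X_2,D^s\}\}\big)\\
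&=\overline{\w^{(s)}}\{\{X_2,K_s\},D^s\}=0 .
\end{align*}
So it suffices to evaluate the last expression in \eqref{eq:sigmaY} in the state $\w^{(0)}$. Put
\[
d_j=b^{-1/2}JR_jJ^*+\pp^\perp y_j\pp^\perp .
\]
By \eqref{eq:intertwine}, $y_j-d_j$ commutes with the magnetic translations and has a rapidly decaying kernel. The state $\w^{(0)}$ is invariant under $\dG(d_j)$, because $\w_\nu$ is invariant under all $T_x$ and the higher bands are empty. Thus $Y_j^0=\dG(y_j-d_j)$ compensates $X_j$, and
\[
\sigma^{\mathrm H}=\overline{\w^{(0)}}\{X_2,Y_1^0\}=-\overline{\w^{(0)}}\{X_2,\dG(d_1)\}=-\overline{\w^{(0)}}\big(\dG(\ii[d_2,d_1])\big).
\]
Finally, $\ii[d_2,d_1]\,\pp=b^{-1}J\,\ii[R_2,R_1]J^*=b^{-1}\pp$. Therefore $\sigma^{\mathrm H}=-b^{-1}\cdot\nu b/2\pi=-\nu/2\pi$.\qed

\appendix

\section{Basic notions on quasi-locality}\label{app:basic}

\subsection{Decay norms and interactions}

We treat the lattice and the Landau level together. Points $x$ range over $\Z^2$ with counting measure in the first case, and over $\R^2$ in the second. Let $\mA_r$ be generated by the $a_y$ with $|y|\le r$, respectively by the $a_m$ with $m\le r^2/2$. Let $\E_r$ be the tracial conditional expectation onto $\mA_r$. Put
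\[
\|A\|_p=\|A\|+\sup_{r\ge0}\jb r^p\|A-\E_rA\|,\qquad \|A\|_{p,x}=\|T_x^{-1}A\|_p,
\]
and let $\mA_\infty$ consist of the elements for which all these norms are finite. An \emph{interaction} $\Phi=\int\Phi_x\,\dd x$ is a measurable family of self-adjoint gauge-invariant elements with $\|\Phi\|_p=\sup_x\|\Phi_x\|_{p,x}<\infty$ for all $p$. Periodic lattice interactions in this sense correspond to the class $B_\infty$ of \cite{MMMTW}.

A map is \emph{tame} if, for every $p$, it is bounded from $\|\cdot\|_{p+d}$ to $\|\cdot\|_p$ with $d$ independent of $p$. Maps act on interactions term by term. A path $\Phi(s)$ \emph{generates} $\alpha_s$ if $\partial_s\alpha_s=\alpha_s\circ\ii[\Phi(s),\cdot\,]$ and $\alpha_0=\mathrm{id}$.

Realize $\LL$ as the lowest Landau level in $L^2(\R^2)$, and let $\varphi_x=U_x\phi_0$. Let $A$ be an even or odd element of the algebra over $\LL$, with $\|A\|\le1$. We compare three ways of measuring its localization:
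\begin{itemize}
\item $u_1(r)$ is the distance from $A$ to the CAR algebra over $L^2(\{|x|\le r\})$;
\item $u_2(r)$ is the supremum over $|x|\ge r$ of the norms of the graded commutators of $A$ with $a(\varphi_x)$ and $a^*(\varphi_x)$;
\item $u_3(r)=\|A-\E_rA\|$.
\end{itemize}

\begin{lemma}\label{lem:support}
For $r,\ell\ge1$, up to additive errors $Cr^C\e^{-\ell^2/C}$,
\[
u_2(r+\ell)\le2u_1(r),\qquad u_1(r+\ell)\le u_3(r),\qquad u_3(r+\ell)\le C\int_r^\infty s^2u_2(s)\,\dd s .
\]
On the lattice, $\|A-\E_rA\|$ is at most a constant times the sum over $|y|>r$ of the norms of the graded commutators with $a_y$ and $a_y^*$.
\end{lemma}

\begin{proof}
We use $\sqrt{2\pi}\,|\phi_m(x)|=|\langle\varphi_x,\phi_m\rangle|\le C\e^{-(|x|-\sqrt{2m})^2/C}$. The first bound follows by cutting off $\varphi_x$.

For the second, cut off the orbitals $m\le r^2/2$ at radius $r+\ell$ and normalize them. They remain orthogonal. They are the images of the $\phi_m$ under a unitary $u$ with $\|u-1\|_{\mathrm{tr}}\le Cr^C\e^{-\ell^2/C}$, and $\|\Gamma(u)-1\|\le\|u-1\|_{\mathrm{tr}}$.

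Finally, $\E_r$ is a product of the contractions $A\mapsto\frac12(A\pm cAc)$, where $c$ runs over the Majorana operators of the discarded modes and the sign is the parity of $A$. This gives the lattice statement and its analogue for orbitals. Inserting $\phi_m=\int\langle\varphi_x,\phi_m\rangle\varphi_x\,\dd x/2\pi$ gives the third bound.
\end{proof}

\begin{lemma}\label{lem:local}
There is an absolute $d$ such that the following hold for all $p$ and $n$, with $p'$ and $C$ depending on $p$ and $n$.
\begin{itemize}
\item[(a)] Multiplication is continuous on $\mA_\infty$. If $A$ or $B$ is even, then
\[
\|[A,B]\|_{p,x}\le C\jb{x-y}^{-n}\|A\|_{p',x}\|B\|_{p',y}.
\]
For an interaction $\Phi$,
\[
\|[\Phi,A]\|_p\le C\big(\|\Phi\|_{p+d}\|A\|_d+\|\Phi\|_d\|A\|_{p+d}\big).
\]
If $|\langle\varphi_x,u\varphi_y\rangle|\le C_k\jb x^2\jb{x-y}^{-k}$ for all $k$, then $[\dG(u),\cdot\,]$ is tame.
\item[(b)] A continuous path of interactions generates automorphisms $\alpha_t$, which are the limits of those generated by its restrictions to bounded sets. If $\|\Phi(t)\|_{p'}\le1$, then $\|\alpha_tA\|_p\le C\jb t^C\|A\|_{p+d}$.
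\item[(c)] For $A=A^*$ one has $\||A|\|_p\le C\|A\|_{2p}$.
\end{itemize}
\end{lemma}

\begin{proof}
On a lattice these are standard consequences of dyadic decomposition and of the Lieb--Robinson bounds \cite{NSY,KS}. The constants do not depend on the number of modes per site. The estimates therefore hold over $L^2(\R^2)$, divided into unit cells, and Lemma~\ref{lem:support} transfers them to $\LL$ with a fixed loss of exponents.

We recall why the growth in (b) is polynomial and involves only one norm of $\Phi$. Let $A$ be supported in a ball of radius $r$, and truncate the interaction at range $r^{1/2}$. For $|t|\le r^{1/4}$, the finite-range bound confines the evolved observable to radius $2r$, up to $O(r^{-\infty})$. By Duhamel's formula the discarded terms contribute $O(r^{3-p'/2})$. For larger $|t|$, use $r^p\le|t|^{4p}$.

Statement (c) follows from $\||A|-|B|\|\le\|A^2-B^2\|^{1/2}$.
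\end{proof}

\subsection{Filters}

Let $w\ge0$ be an even Schwartz function with $\int w=1$, $w(0)>0$ and Fourier support in $(-g,g)$. We obtain it by rescaling one fixed function, and call $g$ its \emph{bandwidth}. Put $\tilde w(t)=\int_{-\infty}^tw-\mathbf 1_{t>0}$. For an interaction $G$ with dynamics $\tau_t$ and derivation $\delta=\ii[G,\cdot\,]$, define, as in \cite{HW,BMNS},
\begin{equation}\label{eq:filter}
\mF A=\int w(t)\tau_tA\,\dd t,\quad \mS A=\int\tilde w(t)\tau_tA\,\dd t,\quad\text{so that}\quad A=\mF A+\delta\mS A .
\end{equation}
Both maps are tame. Suppose that, in some representation, $P'$ is an eigenprojection of $G$ that is separated by $g$ from the rest of the spectrum. Then $\mF A$ commutes with $P'$, and $P'(\mF A)P'=P'AP'$.

For $A=A^*$ and any state $\w$, the function $f(t)=\w(\tau_tA)$ satisfies $|f(0)|\le C\int w\,(|f|+|f'|)$. Hence
\begin{equation}\label{eq:sobolev}
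\pm A\le C\,\mF\big(|A|+|\delta A|\big).
\end{equation}

\subsection{The spatial mean}\label{app:mean}

Let $\sA_s=\operatorname{diag}(\e^{-s},\e^s)$. For $f\in L^\infty(\R^2)$, average $f$ over the rectangle $\sA_s[-\e^{2n},\e^{2n}]^2$ and then over $s\in[0,n]$. Let $\M f=\M_xf(x)$ be the limit along a fixed free ultrafilter in $n$. This is a positive normalized functional. It is invariant under translations and under all $\sA_s$, and it equals the cell average on periodic functions. Both sides of the rectangles tend to infinity, so
\begin{equation}\label{eq:transport}
\M_x\int f(x,y)\,\dd y=\M_y\int f(x,y)\,\dd x\qquad\text{if }|f(x,y)|\le C\jb{x-y}^{-3}.
\end{equation}
For the same reason, the mean of a bounded derivative of a bounded function vanishes. We exchange $\M$ only with uniformly convergent series and with integrals whose integrands are equicontinuous in the integration variable. On the lattice we put $\M_yf(y)=\M_xf(\lfloor x/\sqrt b\rfloor)$.

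We write $\Phi\simeq\Psi$ if two interactions define the same derivation and have the same mean in every state. Automorphisms generated by interactions preserve this relation. By \eqref{eq:transport}, the families $\ii[\Phi,\Psi_x]$ and $\ii[\Phi_x,\Psi]$ are equivalent. In particular, such automorphisms conserve the mean density.

\section{Some technical tools}\label{app:tools}

\subsection{A smooth loss channel}

\begin{lemma}\label{lem:loss}
For large $M$ there is a unital map $\mE(X)=\sum_IK_I^*XK_I$, whose Kraus operators have definite charge and satisfy $\sum_I\|K_I\|_p^2<\infty$ for all $p$, such that
\[
\mE(H)-H\le-\tfrac34H^{(M^2)}+C/M .
\]
\end{lemma}

\begin{proof}
Let $s=M^2/2$ and $t_m=1-\frac12\e^{-m/s}$. For finite sets $I$ of orbitals put
\[
K_I=\Gamma(\operatorname{diag}(t_m))\prod_{m\in I}(1-t_m^2)^{1/2}a_m .
\]
Then $\sum_IK_I^*K_I=1$, and the decay norms are square summable because $1-t_m$ decays exponentially. Moreover $\mE(B_j^*B_j)=\tilde B_j^*\tilde B_j$, where $\tilde B_j$ has the coefficients $c_{mn}t_mt_n$. With $\epsilon_j=\e^{-j/2s}$ and $m+n=j$,
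\[
t_mt_n=\theta_j-\epsilon_j\Big(\cosh\frac{m-n}{2s}-1\Big),\qquad \theta_j=\big(1-\tfrac12\epsilon_j\big)^2\le1-\tfrac34\epsilon_j .
\]
Thus $\tilde B_j=\theta_jB_j-\epsilon_jB_j'$. The binomial estimate $|c_{mn}|\le Cj^{-1/4}\e^{-(m-n)^2/16j}$ gives $\|B_j'\|\le Cj^{5/4}s^{-2}\e^{Cj/s^2}$. By convexity,
\[
\tilde B_j^*\tilde B_j\le\theta_jB_j^*B_j+\frac{\epsilon_j^2}{1-\theta_j}\|B_j'\|^2\le\big(1-\tfrac34\epsilon_j\big)B_j^*B_j+\tfrac43\epsilon_j\|B_j'\|^2 .
\]
For large $s$, the last terms sum to at most $Cs^{-4}\sum_jj^{5/2}\e^{-j/4s}\le Cs^{-1/2}$.
\end{proof}

\subsection{From energy densities to local excitations}

\begin{lemma}\label{lem:dilute}
Let $G$ and the stationary gauge-invariant state $\w$ be invariant under a lattice of translations, and suppose that \eqref{eq:peierls} holds. Let $W$ be an interaction as in \eqref{eq:peierls} whose terms vanish outside a bounded set. Then $W\le\kappa\,\hat G$ in the GNS representation of $\w$.
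\end{lemma}

\begin{proof}
Both operators conserve the charge, so it suffices to test on $A\Omega$, where $A\in\mA_\infty$ has definite charge. For small $\epsilon>0$, consider the following channel on gauge-invariant observables:
\[
\mathcal C(X)=\epsilon A^*XA+(1-\epsilon A^*A)^{1/2}X(1-\epsilon A^*A)^{1/2}.
\]
Apply its translates $\mathcal C_i$ to $\w$, in any order, at all points of a sublattice of large spacing $\ell$. Let $\w'$ be a limit state, and repeat $W$ periodically along the same sublattice.

Let $X$ be a term of $G$ or $W$ in the cell centered at the $j$-th point. Then $|\w'(X)-\w(\mathcal C_jX)|$ is at most
\[
\sum_{i\ne j}\big(\|(\mathcal C_i-1)X\|+\|(\mathcal C_i-1)\mathcal C_jX\|\big)=O(\ell^{-3}).
\]
Multiply \eqref{eq:peierls} by the area of the cell and let $\ell\to\infty$. This gives $\w(\mathcal CW)\le\kappa\,\w((\mathcal C-1)G)$. Both sides vanish at $\epsilon=0$. Since $W\Omega=0$, differentiation there yields
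\[
\w(A^*WA)\le\kappa\operatorname{Re}\w(A^*[G,A])=\kappa\langle A\Omega,\hat GA\Omega\rangle .\qedhere
\]
\end{proof}

\end{document}
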